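# Nearly optimal spectral gaps for Galois towers of hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\epsilon>0$ we construct a closed hyperbolic 3-manifold with an infinite tower of Galois covers whose spectral gaps all exceed $1-\epsilon$. The constant $1$ is optimal.

## 1. Introduction

Let $M$ be a closed hyperbolic 3-manifold, and write $\lambda_1(M)$ for its smallest positive Laplace eigenvalue. Cheng's comparison theorem [Ch] gives
$$\limsup_{j\to\infty}\lambda_1(M_j)\le 1$$
whenever $\mathrm{vol}(M_j)\to\infty$. The three-dimensional form of Selberg's conjecture predicts $\lambda_1\ge1$ along principal congruence towers, which consist of Galois covers of one manifold. We study the existence problem behind this prediction: *can a tower of Galois covers of a closed hyperbolic 3-manifold have a nearly optimal gap?* Earlier work falls into three groups.

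*Congruence covers*: The bound of Blomer–Brumley [BB] toward the Ramanujan conjecture gives $\lambda_1\ge 975/1024\approx0.952$. To our knowledge this is the best bound known for an infinite Galois tower in dimension three.

*Covers of surfaces*: Hide–Magee [HM] and Louder–Magee [LM] obtained nearly optimal gaps for covers of hyperbolic surfaces. Their covers come from random permutation actions of free groups and are not Galois. The method of Bourgain–Gamburd [BG] does treat Galois covers, but the gap it gives is far from optimal.

*Dimension three*: Magee–Thomas [MT] found flat unitary bundles with nearly optimal gap over every closed hyperbolic 3-manifold, and conjectured the same for finite covers. Hide–Petri–Roig-Sanchis–Thomas [HPRT] determined explicit gaps for random orbifolds built from right-angled ideal octahedra.

We answer the question affirmatively.

**Theorem 1.1.** *For every $\epsilon>0$ there is a tower $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ of closed connected orientable hyperbolic 3-manifolds such that every $M_j\to M$ is Galois, the injectivity radius of $M_j$ tends to infinity, and*
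$$\lambda_1(M_j)>1-\epsilon\quad\text{for all }j.$$

In particular, the isometry group of $M_j$ has order at least $\mathrm{vol}(M_j)/\mathrm{vol}(M)$. Theorem 1.1 follows from a relative statement.

**Theorem 1.2.** *Let $M_0$ be a connected finite orbifold cover of a compact right-angled polyhedron $P\subset\mathbb H^3$, and let $\epsilon\in(0,1)$. Then $M_0$ has a finite manifold cover $M$ which admits the following connected Galois covers, each having the same spectrum as $M_0$ in $[0,1-\epsilon]$, with multiplicities:*

1. *a cover with group $\mathrm{SL}_{12}(\mathbb F_p)$, for every large prime $p$ that splits completely in a number field depending only on $P$;*
2. *a tower of covers with groups $\prod_{i\le j}\mathrm{SL}_{12}(\mathbb F_{p_i})$ and injectivity radii tending to infinity.*

The base $M$ depends on $\epsilon$, and our proof needs the right angles. We leave the following open.

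**Question.** Does every closed hyperbolic 3-manifold have a sequence of Galois covers of growing degree with no new eigenvalues below $1-o(1)$?

**Strategy of the proof.** We attach a random involution in $\mathrm{SL}_{12}(\mathbb F_p)$ to each totally geodesic wall of a cover of $P$, in such a way that crossing walls receive commuting involutions. This is a finite-field version of bending [JM]. We require that no wall comes back close to itself, a property called $N$-separation in §2.1. The first step prepares a base with this property.

**Proposition 1.3** (= Proposition 4.1). *For all $\epsilon$ and $N$, the orbifold $M_0$ has an $N$-separated manifold cover whose new eigenvalues exceed $1-\epsilon$.*

The second and main step produces the Galois covers.

**Proposition 1.4** (= Proposition 4.2). *For every $\epsilon$ there is $N$ such that, over any $N$-separated base and for all large admissible $p$, the new eigenvalues of the random Galois cover exceed $1-\epsilon$ with probability at least $1/2$.*

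Both proofs bound sums over a ball of radius $R$ in the reflection group by about $e^R$. We mark boundedly many short subwords of each word and give them independent randomness. Markov's inequality for polynomials shows that this costs only a power of $R$.

For Proposition 1.4, each unmarked block has nearly the optimal norm outside a subspace of relative dimension $p^{-c}$. The marked subwords move these subspaces away from each other, so only boundedly many of them contribute at once. Words that cannot be marked run along totally geodesic planes. They have growth $e^R$, which is exactly what we can afford.

**Plan of the paper.** Section 2 constructs the random covers. Section 3 reduces eigenvalue bounds to norm bounds for decoupled products. Section 4 proves these norm bounds and both theorems. The Appendix bounds the first Neumann eigenvalue of the right-angled dodecahedron.

## 2. The right-angled model

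### 2.1. Reflection groups and their covers

Let $S$ be the set of reflections in the faces of $P$, and let $W=\langle S\rangle$. Write $\rho$ for the action of $W$ on $V=\mathbb R^{3,1}$, and $n_s$ for the outward unit normals. Distinct $s,t$ satisfy $\langle n_s,n_t\rangle=0$ if their faces are adjacent, and $\langle n_s,n_t\rangle<-1$ otherwise. Put $\Pi_sz=\langle z,n_s\rangle n_s$. By Mostow rigidity we may assume that all $n_s$ have coordinates in one number field $\Bbbk$.

For $J\subset S$ let $W_J=\langle J\rangle$. Let $\mathrm{St}(s)$ be the subgroup generated by $s$ and the generators commuting with it. It is the stabilizer of the line $\mathbb Rn_s$.

Fix an interior point $o\in P$. Write $|w|=d(o,wo)$, and let $\ell(w)$ be the word length. We identify elements of $W$ with their ShortLex normal forms, and use three standard facts.

* **(F1)** Normal forms are recognized by a finite deterministic automaton [BH], and their subwords are normal forms.
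* **(F2)** There is $C_0\ge1$ with $C_0^{-1}|w|\le\ell(w)\le C_0|w|$, and with $|uv|\ge|u|+|v|-C_0$ whenever $uv$ is reduced. The last inequality is the Morse lemma.
* **(F3)** A ball of radius $r$ contains at most $Ce^{2r}$ points of $Wo$. If $|u|\le r$ on $U\subset W$, then the regular representation satisfies $\|\mathrm{reg}(1_U)\|\le C(1+r)e^r$. This follows by comparison with convolution by a ball on $L^2(\mathbb H^3)$.

**Definition.** A set $J\subset S$ is *thin* if $\rho(W_J)$ preserves a pair $\{\pm v\}$ with $v\ne0$. Otherwise it is *thick*. A word is thin or thick according to its set of letters.

**Lemma 2.1.**

1. *If $J$ is thin, then $\#\{w\in W_J:|w|\le r\}\le Ce^r$. In particular this holds for $\mathrm{St}(s)$.*
2. *If $J$ is thick, then the nonempty products of the $\Pi_s$, $s\in J$, span $\mathrm{End}(V)$.*

*Proof.* (1) If $v$ is timelike or null, then $W_J$ is finite, because $W$ is discrete and has no parabolic elements. If $v$ is spacelike, then $W_Jo$ lies at a fixed distance from the plane $v^\perp$, and a volume comparison gives the bound.

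(2) The vectors $n_s$, $s\in J$, span $V$, since a vector orthogonal to all of them is fixed by $W_J$. Suppose they split into two nonempty mutually orthogonal families. One family then spans a positive definite subspace, so its members are pairwise orthogonal. For $n_s$ in that family, $W_J$ preserves $\{\pm n_s\}$, a contradiction.

Hence any $s,t\in J$ are joined by a chain of consecutively non-orthogonal normals. The product of the projections along this chain is a nonzero multiple of $z\mapsto\langle z,n_t\rangle n_s$. These maps span $\mathrm{End}(V)$. ∎

A finite right $W$-set $X$ defines an orbifold cover $M_X$ of $P$, and a representation $(\pi(w)f)(x)=f(xw)$ on $\ell^2(X)$. For a finite-dimensional unitary representation $\pi$ of $W$, let $\lambda_0(\pi)$ be the least Laplace eigenvalue on functions satisfying $f(wz)=\pi(w)f(z)$.

If $Y\to X$ is an equivariant surjection, the new eigenvalues of $M_Y\to M_X$ are those of the *new space* $\ell^2(Y)\ominus\ell^2(X)$. If they are positive and $M_X$ is connected, then $M_Y$ is connected.

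**Definition.** A *wall labelling* of $X$ is a family of maps $\alpha_s:X\to I_s$, with the finite sets $I_s$ disjoint, such that $\alpha_s(xw)=\alpha_s(x)$ for $w\in\mathrm{St}(s)$. It is *$N$-separated* if $\alpha_s(xw)\ne\alpha_s(x)$ whenever $w\notin\mathrm{St}(s)$ and $\ell(w)\le N$. We put $I=\bigsqcup_s I_s$.

### 2.2. Involutions in $\mathrm{SL}_{12}(\mathbb F_p)$

For $h\in\mathrm{SL}_3$ define
$$\varphi_s(h)=1+\Pi_s\otimes(h-1)\in\mathrm{SL}_{12}.$$
Each $\varphi_s$ is a homomorphism. For adjacent faces $s,t$, the images of $\varphi_s$ and $\varphi_t$ commute.

Call a prime $p$ *admissible* if it splits completely in $\Bbbk$ and is large enough in terms of $P$. We reduce all matrices modulo a fixed prime above $p$. Put $G=G_p=\mathrm{SL}_{12}(\mathbb F_p)$, so that $|G|\le p^{143}$. Let $\Omega$ be the $\mathrm{GL}_3(\mathbb F_p)$-conjugacy class of $\iota=\mathrm{diag}(-1,-1,1)$. Let $H_s<G$ be the stabilizer of the subspace $n_s\otimes\mathbb F_p^3$. It contains the image of $\varphi_t$ for every generator $t\in\mathrm{St}(s)$.

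The next lemma follows the girth argument of [GHSSV].

**Lemma 2.2.** *There is $c_0>0$ with the following property. Let $s_1\cdots s_k$ be any word with $k\le c_0\log p$, representing $w\in W$. Let $h_1,\dots,h_k$ be members, possibly repeated, of a family of independent uniform elements of $\Omega$. Put $g=\varphi_{s_1}(h_1)\cdots\varphi_{s_k}(h_k)$.*

1. *If $w\neq1$, then $\mathrm{Prob}(g\text{ is scalar})\le 6k/p$.*
2. *If $w\notin\mathrm{St}(s)$, then $\mathrm{Prob}(g\in H_s)\le6k/p$.*

*Proof.* Both events are defined by homogeneous linear equations in the entries of $g$. Write each independent involution as $a\iota a^{-1}$ and clear denominators. The equations become polynomials of degree at most $3k$ in the entries of the matrices $a$.

When all $a=1$, we have $g=\rho(w)\oplus\rho(w)\oplus1$. Over $\Bbbk$, some entry of $\rho(w)-1$ is nonzero in case (1), and some coordinate of $\rho(w)n_s\wedge n_s$ is nonzero in case (2). After clearing denominators, this number is an algebraic integer of norm at most $C^{k+1}$. For small $c_0$ its norm is less than $p$, so its reduction is nonzero.

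Thus one of our polynomials is nonzero. By the Schwartz–Zippel lemma, it vanishes at uniform matrices $a$ with probability at most $3k/p$. These matrices are all invertible with probability at least $1/2$, and we condition on that event. ∎

We decrease $c_0$ so that also $|S|^{c_0\log p}\le p^{1/2}$. The following lemma uses the large dimension of representations of $G$, as in [SX, Go].

**Lemma 2.3.** *Let $s_1\cdots s_m$ be a thick word, and let $\mu$ be the law of $\varphi_{s_1}(h_1)\cdots\varphi_{s_m}(h_m)$ for independent uniform $h_i\in\Omega$. If $p$ is large in terms of $m$, then $\|\sigma(\mu)\|\le p^{-1/600}$ for every unitary representation $\sigma$ of $G$ without nonzero invariant vectors.*

*Proof.* First work over $\mathbb C$. Let $Y$ be the irreducible set of all such products. The Zariski closures of $(Y^{-1}Y)^j$ are irreducible and increasing, so they stabilize by $j=143$ at a subgroup $L$.

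Varying only the $i$-th factor shows that $L$ contains $g^{-1}\varphi_{s_i}(hh')g$, where $g=\varphi_{s_{i+1}}(\iota)\cdots\varphi_{s_m}(\iota)$ and $h,h'$ are any conjugates of $\iota$. The products $hh'$ generate $\mathrm{SL}_3(\mathbb C)$. By downward induction on $i$, the group $L$ contains every $\varphi_{s_i}(\mathrm{SL}_3)$.

Consider the set of $a\in\mathrm{End}(V_{\mathbb C})$ such that $1+a\otimes E_{ij}\in L$ for all $i\ne j$. It contains all multiples of the $\Pi_{s_i}$ and is closed under sums. It is closed under products, because for distinct $i,j,l$
$$[1+a\otimes E_{il},\,1+b\otimes E_{lj}]=1+ab\otimes E_{ij}.$$
By Lemma 2.1 it is all of $\mathrm{End}(V_{\mathbb C})$. Hence $L=\mathrm{SL}_{12}$.

The map $\mathrm{GL}_3^{286m}\to\mathrm{SL}_{12}$ parametrizing $(Y^{-1}Y)^{143}$ is therefore dominant. So some Jacobian minor of size $143$ is nonzero, and it stays nonzero modulo large $p$. It vanishes on a proportion $O(1/p)$ of the $\mathbb F_p$-points. Off its zero set, the fibres have codimension $143$ and bounded degree. Consequently
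$$(\check\mu*\mu)^{*143}=\mu_1+\mu_2,$$
where $\mu_1,\mu_2\ge0$, $\mu_1\le C/|G|$ pointwise, and $\mu_2$ has mass at most $C/p$.

We may assume that $\sigma$ is irreducible. Restriction to $\mathrm{SL}_2(\mathbb F_p)$ gives $\dim\sigma\ge(p-1)/2$, and Plancherel's formula gives $\dim\sigma\cdot\|\sigma(\mu_1)\|^2\le C$. Thus $\|\sigma(\mu)\|^{286}\le Cp^{-1/2}$, which implies the claim. ∎

### 2.3. Two families of covers

**Construction A** (Galois covers). Let $X$ have a wall labelling, and let $\omega\in\Omega^I$. On $X\times G$ put
$$(x,g)\cdot s=\big(xs,\ g\,\varphi_s(\omega_{\alpha_s(x)})\big).$$

**Construction B** (bases). Let $X_0$ be a finite $W$-set. Put $I_s=\{s\}\times G/H_s$, and let $\omega\in\Omega^I$. On $X_0\times G$ put
$$(x,g)\cdot s=\big(xs,\ g\,\varphi_s(\omega_{(s,gH_s)})\big).$$

In both cases, the index read by $s$ is unchanged by $s$ and by the generators commuting with $s$. The Coxeter relations follow, so both formulas define actions of $W$. We write $\pi_\omega$ for the permutation representation. The new space is always taken relative to the first factor.

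In Construction A, left multiplication by $G$ commutes with $W$. A connected cover of this kind is therefore Galois over $M_X$, with group $G$. In Construction B, the maps $\alpha_s(x,g)=(s,gH_s)$ form a wall labelling.

## 3. Product elements of $\mathbb C[W]$

Fix $\delta\in(0,1)$, let $R$ be large, and put $N=\lceil2C_0R\rceil$. Constants in this section depend only on $P$ and $\delta$. We write $a\lesssim b$ if $a\le R^Cb$ for all large $R$.

### 3.1. Decomposition of a ball

**Lemma 3.1.** *There are $m$ and $C_1$ such that, for large $R$, the set $\{w:|w|\le R+2\,\mathrm{diam}P+2\}$ is covered by at most $R^{C_1}$ disjoint sets $U_0v_1U_1\cdots v_kU_k$ with the following properties.*

1. *We have $k\le m$, and each $v_i$ is a thick word of length $m$. Each $U_i$ is a nonempty set of words of a common length $\ell_i$. Every concatenation $u_0v_1\cdots v_ku_k$ with $u_i\in U_i$ is a normal form of length at most $N$.*
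2. *There are $r_i\ge0$ with $|u|\le r_i$ on $U_i$ and $\sum r_i\le R+C_1$.*
3. $\#U_i\le e^{r_i+\delta R}$.

*Proof.* Cut each normal form of length at most $N$, from the left, into *windows* of length $m$ and a remainder shorter than $m$. Group consecutive windows into *runs* of $\lceil N/m^2\rceil$ windows, the last run possibly being shorter. There are at most $m$ runs. In each run mark the first thick window, if there is one. This writes the word as $u_0v_1\cdots v_ku_k$, where the $v_i$ are the marked windows.

The *type* of the word records its length, the positions and letters of the $v_i$, the states of the automaton at both ends of each $v_i$, and the integers $r_i=\lceil|u_i|\rceil$. For fixed $m$, the number of types is polynomial in $R$.

The words of a given type form a product set. Indeed, each remaining condition concerns a single $u_i$: its length, the value of $\lceil|u_i|\rceil$, its effect on the automaton, and the thinness of specified windows. We keep the types that meet the given ball. Then (1) and (2) follow from (F1) and (F2).

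Each $u\in U_i$ has the form $u'y_1\cdots y_qu''$. Here $u'$ is the rest of a run, $u''$ is empty or the remainder, and the $y_j$ are thin windows. The lengths of these parts are determined by the type, and
$$\ell(u')+\ell(u'')\le N/m+2m,\qquad q\le N/m,\qquad\sum_j|y_j|\le r_i+C_0(q+1).$$
By Lemma 2.1, the sum of $e^{-|y|}$ over thin normal forms $y$ of length $m$ is at most $Cm$, with $C$ depending only on $P$. Hence
$$\#U_i\le|S|^{N/m+2m}\,e^{r_i+C_0}\,(Ce^{C_0}m)^{N/m}.$$
This gives (3) when $m$ is large in terms of $\delta$ and $R$ is large in terms of $m$. ∎

**Definition.** A *product element* is an element $A=b_0v_1b_1\cdots v_kb_k\in\mathbb C[W]$ associated with one of these sets, where $b_i$ is supported on $U_i$ and has coefficients of modulus at most $1$.

### 3.2. From norms to eigenvalues

**Proposition 3.2.** *Let $\gamma\in(0,1/2)$, and let $\pi$ be a random finite-dimensional unitary representation of $W$. If $\mathbb E\|\pi(A)\|\le e^{(1+\gamma)R}$ for every product element $A$, then*
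$$\mathrm{Prob}\big(\lambda_0(\pi)\le1-4\gamma^2\big)\lesssim e^{-\gamma R}.$$

*Proof.* Fix a nonnegative $F\in C_c^\infty(0,3)$ equal to $1$ on $[1,2]$. Let $\mathcal K$ be the operator with kernel $F(e^{-R}\cosh d(x,y))$, acting on $\pi$-equivariant functions. On an eigenfunction with eigenvalue $1-\nu^2$, where $0<\nu\le1$, it acts by the scalar
$$4\pi\int_0^\infty F(e^{-R}\cosh r)\,\frac{\sinh\nu r}{\nu}\,\sinh r\,dr\ \ge\ c\,e^{(1+\nu)R}.\tag{3.1}$$
Unfolding the integral gives
$$\|\mathcal K\|\le\mathrm{vol}(P)\sup_{x,y\in P}\|\pi(a_{x,y})\|,\qquad a_{x,y}(w)=F\big(-e^{-R}\langle x,\rho(w)y\rangle\big).$$
The function $a_{x,y}$ is supported in the ball of Lemma 3.1.

Consider one product set. The matrices $Q_i=e^{-r_i}\rho(u_i)$ lie in a fixed bounded set, and
$$a_{x,y}(u_0v_1\cdots v_ku_k)=F\big(-e^{\sum r_i-R}\langle x,\,Q_0\rho(v_1)Q_1\cdots\rho(v_k)Q_k\,y\rangle\big).$$
The right side is a smooth function of $(Q_0,\dots,Q_k)$. On bounded sets, each of its derivatives is bounded independently of $R$, $x$, $y$ and the product set.

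Multiply by a fixed cutoff and expand in a Fourier series on a large cube. The coefficients are dominated by one fixed summable sequence. Each exponential is a product of functions of the separate $u_i$, so it defines a product element that does not depend on $x,y$.

Summing over frequencies and product sets gives $\mathbb E\|\mathcal K\|\lesssim e^{(1+\gamma)R}$. If $\lambda_0(\pi)\le1-4\gamma^2$, then (3.1) gives $\|\mathcal K\|\ge ce^{(1+2\gamma)R}$. The claim follows. ∎

### 3.3. Decoupling

Decoupling through a random partition of the variables is classical [dlPG], and O'Donnell–Zhao [OZ] showed that one block can be decoupled at polynomial cost. We need a version with several blocks. As in the polynomial method of [CGTV], the tool is Markov's inequality: a polynomial $f$ of degree at most $N$ satisfies $\sup_{[0,1]}\|f'\|\le2N^2\sup_{[0,1]}\|f\|$. By duality this holds for coefficients in any normed space.

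**Lemma 3.3.** *Let $\omega=(\omega_\alpha)_{\alpha\in I}$ be independent random variables with values in a finite set, and let $q\geq1$. Let $\Psi(\omega^0,\dots,\omega^q)$ be a linear combination of monomials, with coefficients in a normed space. Assume that each monomial is a product of at most $N$ indicators $1[\omega^0_\alpha=h]$ and of one indicator $1[\omega^j_\alpha=h]$ for each $1\le j\le q$, and that all indices $\alpha$ in the monomial are distinct. Then, for independent copies $\omega^0,\dots,\omega^q$ of $\omega$,*
$$\mathbb E\|\Psi(\omega,\dots,\omega)\|\le2(8qN^2)^q\,\mathbb E\|\Psi(\omega^0,\dots,\omega^q)\|.$$

*Proof.* Take $t_0,\dots,t_q\ge0$ with $\sum t_j\le1$. Independently assign each index $\alpha$ to slot $j$ with probability $t_j$, and otherwise to no slot. Put $\omega^j_\alpha=\omega_\alpha$ if $\alpha$ is assigned to $j$, and sample all other $\omega^j_\alpha$ afresh. The resulting $\omega^j$ are independent copies of $\omega$.

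Let $f(t)=\mathbb E[\Psi(\omega^0,\dots,\omega^q)\mid\omega]$. The indices in a monomial are distinct, so $f(t)$ is obtained by replacing each $1[\omega^j_\alpha=h]$ with
$$t_j\,1[\omega_\alpha=h]+(1-t_j)\,\mathrm{Prob}(\omega_\alpha=h).$$
Thus $f$ extends to a polynomial with values in $L^1$. It has degree at most $N$ in $t_0$ and at most $1$ in each other variable, and $f(1,\dots,1)=\Psi(\omega,\dots,\omega)$.

By Jensen's inequality, $\|f(t)\|_{L^1}\le\mathbb E\|\Psi(\omega^0,\dots,\omega^q)\|$ on the box
$$0\le t_0\le1-\frac1{4N^2},\qquad0\le t_j\le\frac1{4qN^2}\quad(j\ge1).$$
Extrapolating linearly to $t_j=1$ costs a factor at most $8qN^2$ for each $j\ge1$. By Markov's inequality, extrapolating to $t_0=1$ costs a factor at most $2$. ∎

Consider either construction, with independent coordinates $\omega_\alpha$. For a product element $A$, define its *decoupled product*
$$\widetilde A=B_0Z_1B_1\cdots Z_kB_k.$$
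Here $B_i=\pi_{\omega^0}(b_i)$. If $v_i=s_1\cdots s_m$, then $Z_i=\pi_{\omega^{i,1}}(s_1)\cdots\pi_{\omega^{i,m}}(s_m)$. All the copies $\omega^0,\omega^{i,j}$ of $\omega$ are independent. Every factor preserves the new space, and $\|\cdot\|_{\rm new}$ denotes the operator norm there.

Suppose that the following holds.

**(D)** Along any reduced word of length at most $N$, from any starting point and for any possible values of the variables at each step, the indices read are distinct.

Expanding over the values read at each step then puts $\widetilde A$ in the form required by Lemma 3.3, with $q=km\le m^2$. (If $k=0$, there is nothing to decouple.) Hence
$$\mathbb E\|\pi_\omega(A)\|_{\rm new}\lesssim\mathbb E\|\widetilde A\|_{\rm new}.\tag{3.2}$$

If $sus$ is a subword of a reduced word, then $su\notin\mathrm{St}(s)$. So (D) holds in Construction A whenever the labelling is $N$-separated.

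## 4. Spectral gaps of the random covers

### 4.1. Estimate for the base

We use the matrix Khintchine inequality [Tr, Theorem 4.1.1]. For $n\times n$ matrices $Y_\alpha$ and independent uniform signs $\xi_\alpha$,
$$\mathbb E\Big\|\sum\xi_\alpha Y_\alpha\Big\|\le\sqrt{2\log2n}\ \max\Big(\Big\|\sum Y_\alpha Y_\alpha^*\Big\|,\Big\|\sum Y_\alpha^*Y_\alpha\Big\|\Big)^{1/2}.\tag{4.1}$$

**Proposition 4.1.** *Let $X_0$ be a finite transitive $W$-set, let $\epsilon\in(0,1)$, and let $N_0\ge1$. There is a finite transitive $W$-set $X\to X_0$ with an $N_0$-separated wall labelling, such that $M_X$ is a manifold and all new eigenvalues of $M_X\to M_{X_0}$ exceed $1-\epsilon$.*

*Proof.* Fix $\delta$ with $16\delta^2<\epsilon$. Take a large admissible $p$ and put $R=(\log p)^{1/3}$, so that $N\ge N_0$. Constants may now depend on $X_0$ as well. Let $\varrho$ be the right regular representation of $G$.

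*Step 1: a short list of involutions.* There is a list $T$ of $\lceil e^{8R}\rceil$ elements of $\Omega$ such that, for every $s\in S$:

* **(T1)** If $j\le2N$ and the word $s_1\cdots s_j$ represents an element outside $\mathrm{St}(s)$, then $\varphi_{s_1}(h_1)\cdots\varphi_{s_j}(h_j)\notin H_s$ for all $h_1,\dots,h_j\in T$.
* **(T2)** The averages of $\varrho(\varphi_s(h))$ over $T$ and over $\Omega$ differ by at most $e^{-3R}$ in norm.

Indeed, choose the entries of $T$ independently and uniformly. By Lemma 2.2 and a union bound, (T1) fails with probability at most $e^{O(R^2)}/p=o(1)$. By symmetrization and (4.1), the expected difference in (T2) is $O(R^{3/2}e^{-4R})$. This is the sampling estimate behind the Alon–Roichman theorem [AR].

We use Construction B, with the $\omega_\alpha$ independent uniform entries of $T$. By (T1), condition (D) holds and the labelling is $N$-separated.

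*Step 2: returns to a wall.* For $\alpha\in I_s$, let $1_\alpha$ be the projection onto functions supported on the points labelled $\alpha$. Call $\pi_\omega(t)$, for $t\in S$ and $\omega\in T^I$, a *step*. Let $U$ be a set of words of length at most $N$ that represent distinct elements, all with $|u|\le r$. Let $D=\sum_{u\in U}c_uQ_u$, where $|c_u|\le1$ and $Q_u$ is a product of steps along $u$, possibly with diagonal sign matrices inserted. We claim that
$$\|D1_\alpha\|,\ \|1_\alpha D\|\le C(1+r)e^r.\tag{4.2}$$

By (T1), $1_\alpha Q_u^*Q_{u'}1_\alpha=0$ unless $w=u^{-1}u'$ lies in $\mathrm{St}(s)$. Given $w$, the point $u^{-1}o$ is within distance $r$ of both $o$ and $wo$. It therefore lies in a ball of radius $r-|w|/2+C$. By (F3) and Lemma 2.1,
$$\|D1_\alpha\|^2\le\sum_{w\in\mathrm{St}(s),\ |w|\le2r}Ce^{2r-|w|}\le C(1+r)e^{2r}.$$
Applying this to $D^*$ gives the other bound.

*Step 3: reduction to random signs.* By (T2) and Lemma 2.3,
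$$\|\mathbb EZ_i\|_{\rm new}\le p^{-1/600}+me^{-3R}\lesssim e^{-3R}.$$
By (F3), $\prod_i\|B_i\|\le\prod_i\#U_i\lesssim e^{2R}$. So replacing every $Z_i$ by $Z_i-\mathbb EZ_i$ changes $\widetilde A$ by $\lesssim e^{-R}$ on the new space. We bound the resulting operator on the whole space.

If $Z=z_1\cdots z_m$ is a product of independent steps, then
$$Z-\mathbb EZ=\sum_{j=1}^m(\mathbb Ez_1)\cdots(\mathbb Ez_{j-1})\,(z_j-\mathbb Ez_j)\,z_{j+1}\cdots z_m.$$
Expand every $Z_i-\mathbb EZ_i$ in this way. By Jensen's inequality, replacing each mean with an independent copy can only increase the expected norm of a term. Each marked window then contains one difference $\pi_\omega(s)-\pi_{\omega'}(s)$, where $\omega,\omega'$ occur nowhere else.

Exchanging $\omega_\alpha$ and $\omega'_\alpha$ changes the sign of the rows of this difference labelled $\alpha$. So its law is unchanged if we multiply it on the left by $\mathcal E=\sum_{\alpha\in I_s}\xi_\alpha1_\alpha$, with independent uniform signs $\xi_\alpha$. Now expand the differences and condition on all the steps. It remains to bound boundedly many expressions $\mathbb E_\xi\|\Phi_k\|$, where
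$$\Phi_j=D_0\mathcal E_1D_1\cdots\mathcal E_jD_j.$$
The $\mathcal E_i$ are independent, and $D_i$ is $B_i$ multiplied on each side by at most $m$ steps.

*Step 4: induction.* Apply (4.1) to $\Phi_j=\sum_\alpha\xi_\alpha\Phi_{j-1}1_\alpha D_j$. The logarithm of the dimension is $O(R^3)$, so
$$\mathbb E\|\Phi_j\|\lesssim\mathbb E\Big[\|\Phi_{j-1}\|\max_\alpha\|1_\alpha D_j\|+\|D_j\|\max_\alpha\|\Phi_{j-1}1_\alpha\|\Big].$$
The words occurring in $D_j$ and $\Phi_{j-1}$ are distinct subwords of normal forms, so (4.2) applies to both. Together with Lemma 3.1(3), this gives
$$\mathbb E\|\Phi_j\|\lesssim e^{r_j}\,\mathbb E\|\Phi_{j-1}\|+e^{r_0+\dots+r_j+\delta R}.$$
Since $\|\Phi_0\|\le e^{r_0+\delta R}$, we obtain $\mathbb E\|\Phi_k\|\lesssim e^{(1+\delta)R}$.

By (3.2), $\mathbb E\|\pi_\omega(A)\|_{\rm new}\le e^{(1+2\delta)R}$ for large $p$. Proposition 3.2 now gives an $\omega$ for which all new eigenvalues exceed $1-16\delta^2$. In particular $X=X_0\times G$ is transitive.

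Finally, every nontrivial element of finite order in $W$ is conjugate to a product of distinct commuting generators. If $s$ is one of them, this product multiplies $g$ by a matrix acting nontrivially on $n_s\otimes\mathbb F_p^3$. So it has no fixed point in $X$, and $M_X$ is a manifold. ∎

### 4.2. Estimate for the Galois covers

Here the base stays fixed while $p\to\infty$, so the logarithmic factor in (4.1) is unbounded. We use Gluck's character bound [Gl] instead: every nontrivial irreducible character $\chi$ of $G$ satisfies
$$|\chi(g)|\le Cp^{-1/2}\chi(1)\quad\text{for all non-scalar }g\in G.\tag{4.3}$$

**Proposition 4.2.** *For every $\epsilon\in(0,1)$ there is $N$ with the following property. Let $X$ be a finite $W$-set with an $N$-separated wall labelling. Let $p$ be admissible and large enough in terms of $X$ and $\epsilon$. In Construction A, choose $\omega\in\Omega^I$ uniformly. Then, with probability at least $1/2$, all new eigenvalues of $M_{X\times G}\to M_X$ exceed $1-\epsilon$.*

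*Proof.* Choose $\eta>0$ so that $\gamma=(2C_0+2)\eta$ satisfies $4\gamma^2<\epsilon$. Put
$$\kappa=\tfrac13\min\big(c_0\eta,\tfrac1{600}\big),\qquad j_0=\lceil144/\kappa\rceil,\qquad\delta=2^{-j_0}\eta.$$
We fix a large $R$ depending only on $P$ and $\epsilon$, put $N=\lceil2C_0R\rceil$, and then let $p\to\infty$. The constants implicit in $\lesssim$ do not depend on $X$ or $p$.

The new space is a sum of copies of the representations $\pi_\omega^\sigma$ on $\ell^2(X;\mathbb C^d)$ given by
$$(\pi^\sigma_\omega(s)f)(x)=\sigma\big(\varphi_s(\omega_{\alpha_s(x)})\big)f(xs).$$
Here $\sigma$ runs over the nontrivial irreducible representations of $G$, and $d=\dim\sigma$. Fix a product element $A$, and regard $B_i$ and $Z_i$ as operators on these spaces.

*Step 1: each block has few large singular values.* Put $\Lambda_i=\|\mathrm{reg}(1_{U_i})\|$, so that $1\le\Lambda_i\lesssim e^{r_i}$. Use the singular value decomposition to write $B_i=B_i'+B_i''$, where $B_i''$ consists of the singular values larger than $e^{\eta\ell_i}\Lambda_i$. Both summands have norm at most $\#U_i$. We claim that, outside a set of $\omega^0$ of probability $o(1)$,
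$$\mathrm{rank}\,B_i''\le p^{-2\kappa}d\quad\text{for all }i\text{ and all }\sigma.\tag{4.4}$$

If $\ell_i=0$, then $B_i''=0$. Otherwise put $t=\lfloor c_0\log p/(2\ell_i)\rfloor$. Expand the trace of $(B_i^*B_i)^t$ over $x\in X$ and over words $u_1^{-1}u_2\cdots u_{2t-1}^{-1}u_{2t}$ with $u_j\in U_i$. There are at most $|S|^{2t\ell_i}\le p^{1/2}$ such words, and at most $\Lambda_i^{2t}$ of them represent $1\in W$.

Let $\beta_i$ be the proportion of pairs $(x,\text{word})$ for which the word is nontrivial in $W$ but the product of the involutions read from $x$ is scalar. Lemma 2.2 gives $\mathbb E\beta_i=O(\log p/p)$. So, with probability $1-o(1)$, we have $\beta_i\le p^{-1/2}$ for every $i$. This event does not depend on $\sigma$ or on the coefficients of $A$. On it, (4.3) gives
$$\frac{\mathrm{Tr}\,(B_i^*B_i)^t}{|X|\,d}\le\Lambda_i^{2t}+C\le C'\Lambda_i^{2t}.$$
Hence
$$\mathrm{rank}\,B_i''\le C'|X|\,e^{-2t\eta\ell_i}d\le C'|X|\,e^{2\eta N}p^{-c_0\eta}d,$$
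which proves (4.4) for large $p$. Fix such an $\omega^0$.

*Step 2: a marked window separates two operators of small rank.* Let $K,K'$ be fixed operators of norm at most $1$ and rank at most $p^{-2\kappa}d$. Write $\|\cdot\|_2$ for the Hilbert–Schmidt norm. We claim that
$$\mathbb E\|KZ_iK'\|_2^2\le p^{-\kappa}\|K\|_2\|K'\|_2.\tag{4.5}$$

We have $(Z_if)(x)=\sigma(g_x)f(xv_i)$, where each $g_x$ has the law $\mu$ of Lemma 2.3. Let $K_x$ be the block column of $K$ at $x$, and let $K'_y$ be the block row of $K'$ at $y$. Put $a_x=K_x^*K_x$ and $a'_x=K'_{xv_i}(K'_{xv_i})^*$. Since $KZ_iK'=\sum_xK_x\sigma(g_x)K'_{xv_i}$, the Cauchy–Schwarz inequality gives
$$\|KZ_iK'\|_2^2\le|X|\sum_x\mathrm{Tr}\big(a_x\,\sigma(g_x)\,a'_x\,\sigma(g_x)^*\big).$$
By Schur's lemma, conjugation by $\sigma$ fixes no nonzero traceless matrix. Applying Lemma 2.3 to this representation, we get
$$\mathbb E\,\mathrm{Tr}\big(a_x\sigma(g_x)a'_x\sigma(g_x)^*\big)\le\frac{\mathrm{Tr}\,a_x\,\mathrm{Tr}\,a'_x}{d}+p^{-1/600}\|a_x\|_2\|a'_x\|_2.$$
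Now $\mathrm{Tr}\,a_x\le\|K\|_2^2\le p^{-2\kappa}d$ and $\|a_x\|_2\le\|K\|_2$, and likewise for $a'_x$. Therefore
$$\mathbb E\|KZ_iK'\|_2^2\le2|X|^2p^{-2\kappa}\|K\|_2\|K'\|_2,$$
which gives (4.5) for large $p$.

*Step 3: terms with many large factors.* Substitute $B_i=B_i'+B_i''$ into $\widetilde A$ and expand. There are at most $2^{m+1}$ terms. In one term, divide the $i$-th block by $\#U_i$, so that every factor has norm at most $1$.

We claim that any product $K$ of consecutive factors containing at least $2^j$ blocks $B''$ satisfies
$$\mathbb E\|K\|_2^2\le p^{-j\kappa}d.$$
For $j=0$ this follows from (4.4). For $j\ge1$, write $K=K_1Z_iK_2$, where each of $K_1,K_2$ contains at least $2^{j-1}$ such blocks. Both have rank at most $p^{-2\kappa}d$. Given $\omega^0$, the pair $(K_1,K_2)$ is independent of $Z_i$. So the claim follows from (4.5), the Cauchy–Schwarz inequality and induction.

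We have $\sum_\sigma\dim\sigma\le p^{143}$ and $j_0\kappa\ge144$. Thus a normalized term $K$ with at least $2^{j_0}$ blocks $B''$ satisfies $\mathbb E\max_\sigma\|K\|^2\le1/p$. As $R$ is fixed, these terms contribute $o(1)$ to $\mathbb E\|\widetilde A\|_{\rm new}$. So do the exceptional $\omega^0$ of Step 1, because $\|\widetilde A\|\le\prod_i\#U_i$ always.

*Step 4: the remaining terms.* We have $\|B_i'\|\lesssim e^{r_i+\eta\ell_i}$ and $\|B_i''\|\le e^{r_i+\delta R}$. A term with fewer than $2^{j_0}$ blocks $B''$ therefore has norm
$$\lesssim\exp\big(R+\eta N+2^{j_0}\delta R\big)\lesssim e^{(1+(2C_0+1)\eta)R}.$$
By (3.2), if $R$ was chosen large enough, then for all large $p$ every product element satisfies
$$\mathbb E\|\pi_\omega(A)\|_{\rm new}\le e^{(1+\gamma)R}.$$
We may also assume that $R$ was chosen so that the probability bound of Proposition 3.2 is below $1/2$. That proposition then gives the result. ∎

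### 4.3. Proofs of Theorems 1.2 and 1.1

*Proof of Theorem 1.2.* Write $M_0=M_{X_0}$. Take $N$ from Proposition 4.2, and then take $X$ from Proposition 4.1 with $N_0=N$. Put $M=M_X$. Proposition 4.2 gives part (1): the cover is connected because its new eigenvalues are positive.

For part (2), we construct
$$Y_j=X\times G_{p_1}\times\dots\times G_{p_j}$$
inductively, starting from $Y_0=X$. Pull the wall labelling of $X$ back to $Y_{j-1}$, where it is still $N$-separated. Apply Proposition 4.2 to $Y_{j-1}$ with a large admissible prime $p_j$.

By Lemma 2.2, the probability that some $w\ne1$ with $\ell(w)\le j$ fixes a point of $Y_j$ tends to zero as $p_j\to\infty$. We can therefore choose $Y_j$ with no such fixed point, and with all new eigenvalues over $Y_{j-1}$ larger than $1-\epsilon$.

The manifolds $M_j=M_{Y_j}$ are connected and have the required spectrum. Their injectivity radii tend to infinity by (F2). All labels depend only on the coordinate in $X$, so left multiplication by $G_{p_1}\times\dots\times G_{p_j}$ commutes with $W$. This group acts simply transitively on the fibres of $Y_j\to X$. Hence $M_j\to M$ is Galois with this group. ∎

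*Proof of Theorem 1.1.* Assume $\epsilon<1$. Let $P$ be the regular right-angled dodecahedron, and let $M_0$ be its orientation double cover. The spectrum of $M_0$ is the union of the Neumann and Dirichlet spectra of $P$. The Dirichlet eigenvalues are at least $1$, the bottom of the spectrum of $\mathbb H^3$. The positive Neumann eigenvalues are at least $1$ by Lemma A.1. So $0$ is the only eigenvalue of $M_0$ in $[0,1-\epsilon]$, and Theorem 1.2(2) gives the tower. ∎

## Appendix A. The first eigenvalue of the dodecahedron

**Lemma A.1.** *The first positive Neumann eigenvalue of the regular right-angled dodecahedron $P$ is at least $1$.*

*Proof.* We use the sharp diameter bound of Kröger and Bakry–Qian, in the form given in [AC]. For a convex domain in $\mathbb H^3$ of diameter $2L$, the first positive Neumann eigenvalue is at least the first positive eigenvalue $\lambda$ of
$$(\cosh^2t\cdot u')'+\lambda\cosh^2t\cdot u=0,\qquad u'(\pm L)=0.$$
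The bound extends to convex polyhedra by smooth convex approximation.

The corresponding eigenfunction $u$ is odd. The function $\psi=u\cosh t$ satisfies $\psi''=(1-\lambda)\psi$ and $\psi'(L)/\psi(L)=\tanh L$. If $\lambda\le1$, then $\psi'(L)/\psi(L)\ge1/L$. Hence $\lambda>1$ whenever $L\tanh L<1$.

The dodecahedron has three pairwise orthogonal planes of symmetry, and their lines of intersection pass through midpoints of edges. Choose a first nonconstant Neumann eigenfunction $f$ that is even or odd under each of the three reflections. If $f$ is odd under some reflection, number that one third. Let $Q$ be a quarter of $P$ cut out by the first two planes. Then $f$ has mean zero on $Q$, and its Rayleigh quotients on $Q$ and $P$ agree. It therefore suffices to bound the diameter of $Q$.

Let $\tau=(1+\sqrt5)/2$. The edge length $a$ of $P$ satisfies $\cosh a=\tau$. Adjacent vertices subtend an angle with cosine $\sqrt5/3$ at the centre. The law of cosines then gives $\sinh^2b=3\tau/2$ for the circumradius $b$.

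Two vertices that are not antipodal subtend an angle with cosine at least $-\sqrt5/3$. Their distance $d$ thus satisfies
$$\cosh d\le1+\Big(1+\frac{\sqrt5}3\Big)\frac{3\tau}2=1+\tau^3<5.24.$$
The distance $d$ from the midpoint of an edge to any point of $P$ satisfies
$$\cosh d\le\frac{\cosh2b}{\cosh(a/2)}=\frac{\sqrt2\,(1+3\tau)}{\tau}<5.24.$$

Every vertex of $Q$ is a vertex of $P$ or the midpoint of an edge, and $Q$ contains no antipodal pair of vertices of $P$. So the diameter $2L$ of $Q$ satisfies $\cosh2L<5.24$. This gives $L<1.18$ and $\tanh L<0.83$, whence $L\tanh L<1$. ∎
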